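\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{lem}[Thm]{Lemma}
\newtheorem{defn}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\newcommand{\one}{\mathbf{1}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\TL}{\mathrm{TL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\FPdim}{FPdim}

\begin{document}
\title{Supertransitivity and the index of finite depth subfactors}
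\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the supertransitivity of a finite depth subfactor is bounded in terms of its index. If the index $I\geq 4$ has degree $h$ over $\BQ$, the supertransitivity is less than $4(hI)^3$. At integer index it is at most $5$, and this is optimal. Thus Jones's question on the boundedness of supertransitivity has a positive answer at every fixed index, and uniformly over all integer indices. We also show that the supertransitivity is less than $p^h$ for each prime $p$ not dividing the norm of the global index. This last bound is sharp for the Haagerup and extended Haagerup subfactors.
\end{abstract}
\maketitle

\section{Introduction}
Subfactors of finite depth are a principal source of fusion categories that do not come from finite groups or quantum groups \cite{AH99,BMPS12,JMS14}. Let $N\subset M$ be a subfactor of type $\mathrm{II}_1$ with index $4\leq I<\infty$. The Jones projections \cite{Jones83} give an inclusion
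\[
\TL_k\subseteq P_k=N'\cap M_{k-1}
\]
of the Temperley--Lieb algebra in the $k$th higher relative commutant. The subfactor is called \emph{$n$-supertransitive} if $\TL_k=P_k$ for all $k\leq n$, that is, if its principal graph is a path up to depth $n$. Jones introduced this notion as an analogue of multiple transitivity for permutation groups, and raised the question whether it is bounded once the Temperley--Lieb standard invariants are excluded; see \cite{Jones12,JMS14}. The largest value known at finite depth and index at least $4$ is $7$, for the extended Haagerup subfactor \cite{BMPS12}.

At small index the question is answered by classification, which has reached index $21/4$ \cite{JMS14,AMP23}. An essential ingredient is the theorem that the index of a finite depth subfactor is a cyclotomic integer \cite{ENO05}. Asaeda and Yasuda used it to exclude the long graphs in the Haagerup family \cite{AY09}. Calegari, Morrison and Snyder proved that, outside types $A$ and $D$, only finitely many of the graphs obtained by attaching a path to a fixed finite graph can be principal graphs \cite{CMS11}. Calegari and Guo extended the method to several paths \cite{CG18}.

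In these results the branching part of the principal graph is prescribed. At larger index there is no list of the possible branching parts, and already at index $6$ there are infinitely many standard invariants of finite depth. To our knowledge, the supertransitivity was not known to be bounded there. We give bounds that hold at every index and use no information on the graph beyond its initial path. Recall that the \emph{global index} of a finite depth subfactor is the global dimension of its even part.

\begin{Thm}\label{thm:intro}
Let $N\subset M$ be an $n$-supertransitive subfactor of finite depth and index $I\geq4$, and put $h=[\BQ(I):\BQ]$.
\begin{enumerate}
\item We have $n<4(hI)^3$.
\item If $I$ is an integer, then $n\leq 5$.
\item If a prime $p$ does not divide the norm of the global index, then $n<p^h$.
\end{enumerate}
\end{Thm}

By (1), the Temperley--Lieb planar algebra of index $I\geq 4$ cannot be approximated by finite depth subfactor planar algebras of the same index. The bound in (2) is attained by the subfactor with principal graph $E_8^{(1)}$. For the Haagerup and extended Haagerup subfactors, (3) reads $n\leq 3$ and $n\leq 7$, and these are their actual supertransitivities. The proof of (2) does not use unitarity, and it yields the following.

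\begin{Cor}\label{cor:intro}
Let $X$ be an object of a weakly integral fusion category, for example a module over a semisimple Hopf algebra over $\BC$. If $\FPdim(X)\geq 2$, then
\[
\dim\End\bigl((X\otimes X^*)^{\otimes 3}\bigr)\geq 133.
\]
Equality holds for the two-dimensional irreducible representations of the binary icosahedral group.
\end{Cor}

Our use of Galois conjugation draws on the proof by Li and Ruan that a modular category with property F is weakly integral \cite{LR26}. They estimate the normalized trace of a unitary operator, show that equality forces the operator to be scalar, and repeat the argument in every Galois conjugate. To treat degenerate categories they pass to the Drinfeld center. A similar equality case appears below, with the twist of the Drinfeld center as the unitary operator. Positivity is given in our setting, so we do not need the amplification by which they prove their estimate.

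The key step is to find an atom in the spectral measure of this twist. Let $\CC$ be the even part of the subfactor, and write ${}_NL^2(M)_N=\one\oplus Y$. The twist on the object of $\ZZ(\CC)$ induced from $Y$ defines a positive measure $m_Y$ on the roots of unity. By a formula of Ng and Schauenburg \cite{NS07}, its moments are the Frobenius--Schur indicators of $Y$, and supertransitivity gives
\[
\int z\,dm_Y=0,\qquad \int z^k\,dm_Y=1\quad(2\leq k\leq n).
\]
The equality case of the trace estimate, applied to the dual even part, shows that $m_Y$ has an atom of mass at least $1-1/\dim(\CC)$ at $z=1$ (Proposition \ref{prop:atom}). The moments then force all other atoms to be small. On the other hand, the first moment vanishes in every Galois conjugate of $\CC$ over $\BQ(I)$, and these conjugations move the atoms without changing their masses. After averaging over them, the roots of unity of large order contribute almost nothing, and the atom at $1$ cannot be cancelled.

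Two further ideas are borrowed. The use of sums of twists over induced objects as an arithmetic obstruction is due to Ostrik \cite{Ostrik03,Ostrik15}, and was developed by Larson \cite{Larson14}, in classifications at small rank. For integer index we replace the twist by the fusion matrix, and apply Siegel's bound on traces in the way Thompson applied it to group characters \cite[Problem~3.15]{Isaacs}.

We do not obtain a bound valid for all indices simultaneously. That form of Jones's question is not settled here, and Remark \ref{rmk:limit} explains the limitation of the method.

Section \ref{sec:prelim} collects the background on fusion categories, indicators and subfactors. Section \ref{sec:integral} treats integer index and proves Corollary \ref{cor:intro}. Section \ref{sec:general} studies the twist measure and proves the general bound. Section \ref{sec:primes} relates supertransitivity to the primes dividing the global index.

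\section{Preliminaries}\label{sec:prelim}
This section fixes notation and states the results that we quote. Our references are \cite{ENO05,EGNO} for fusion categories and \cite{GHJ89,JonesPA,JMS14} for subfactors.

\subsection{Fusion categories}
All fusion categories are over $\BC$. For a fusion category $\CC$, we write $\Irr(\CC)$ for its simple objects up to isomorphism, $K_0(\CC)$ for its Grothendieck ring, and $N_a$ for the matrix of left multiplication by $a\in K_0(\CC)$ in the basis $\Irr(\CC)$. Put
\[
[V:W]=\dim\Hom_{\CC}(W,V).
\]
The canonical trace $\tau:K_0(\CC)\to\BZ$ is given by $\tau(V)=[V:\one]$.

A pseudounitary fusion category will always carry its unique spherical structure with $d(W)=\FPdim(W)$ for all $W$. Then $\dim(\CC)=\sum_{W\in\Irr(\CC)}d(W)^2$. Unitary fusion categories are pseudounitary. We call $\CC$ \emph{integral} if all $\FPdim(W)$ are integers, and \emph{weakly integral} if $\FPdim(\CC)$ is an integer. In the latter case $\CC$ is pseudounitary and $\FPdim(W)^2\in\BZ$ for simple $W$ \cite[Section~8]{ENO05}.

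\subsection{The Drinfeld center and Frobenius--Schur indicators}
Let $\CC$ be pseudounitary, and let $F:\ZZ(\CC)\to\CC$ be the forgetful functor from its Drinfeld center. The center is a pseudounitary modular category, and $d(Z)=d(F(Z))$. Its twists $\theta_Z$, $Z\in\Irr(\ZZ(\CC))$, are roots of unity. The least common multiple $e$ of their orders is the \emph{Frobenius--Schur exponent} of $\CC$.

For $W\in\CC$ and $k\geq1$, the pivotal structure defines a rotation operator on $\Hom_{\CC}(\one,W^{\otimes k})$ whose $k$th power is the identity. Its trace is the \emph{Frobenius--Schur indicator} $\nu_k(W)$. In particular $\nu_1(W)=[W:\one]$. Put $\nu_0(W)=d(W)$. Then
\begin{equation}\label{eq:NS}
\nu_k(W)=\frac{1}{\dim(\CC)}\sum_{Z\in\Irr(\ZZ(\CC))}[F(Z):W]\,d(Z)\,\theta_Z^{\,k},\qquad k\geq0.
\end{equation}
For $k\geq1$ this is \cite[Thm.~4.1]{NS07}. For $k=0$ it says that the object induced from $W$ has dimension $d(W)\dim(\CC)$. The formula shows that $\nu_k$ is additive.

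The algebra $K_0(\CC)\otimes\BC$ is semisimple. The \emph{formal codegrees} $f_E$ of its irreducible representations $E$ are determined by
\begin{equation}\label{eq:codegree}
\tau=\sum_E \frac{1}{f_E}\Tr_E .
\end{equation}
By \cite[Thm.~2.13]{Ostrik15}, for each $E$ there is a simple object $Z_E\in\ZZ(\CC)$ with $f_E=\dim(\CC)/d(Z_E)$. Hence the formal codegrees of an integral fusion category are rational.

\subsection{Subfactors and supertransitivity}\label{sec:subfactor}
Let $N\subset M$ be an irreducible subfactor of finite depth and index $I\geq4$. Its \emph{even part} is the unitary fusion category $\CC$ of $N$--$N$ bimodules generated by
\[
A={}_NL^2(M)_N=\one\oplus Y.
\]
The object $A$ is a self-dual separable algebra with $d(A)=I$, and $[Y:\one]=0$. If $\Gamma$ is the bipartite adjacency matrix of the principal graph, then $N_A=\Gamma\Gamma^{t}$, so $N_A$ is positive semidefinite.

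The \emph{dual even part} is the unitary fusion category $\DD={}_A\CC_A$ of $A$-bimodules in $\CC$. Its unit object is $A$, and $\dim(\DD)=\dim(\CC)$. By \cite{Sch01} there is a braided equivalence
\begin{equation}\label{eq:Morita}
\ZZ(\CC)\xrightarrow{\ \sim\ }\ZZ(\DD),\qquad Z\longmapsto F(Z)\otimes A.
\end{equation}
Here $A$ acts on the right by multiplication, and on the left by the half-braiding of $Z$ followed by multiplication. The equivalence preserves Frobenius--Perron dimensions, so it preserves the spherical structures and the twists.

The spaces $P_k\cong\Hom_{\CC}(\one,A^{\otimes k})$ belong to the planar algebra of the subfactor. Under this identification, the rotation operator of $A$ is the rotation of a $2k$-point disc by two boundary points. The Temperley--Lieb diagrams in $P_k$ correspond to the noncrossing partitions of $k$ points on a circle, and the rotation moves these points by one step. For loop value $\sqrt I\geq2$ the Gram matrix of the diagrams is nonsingular, so they are linearly independent. Thus the subfactor is $n$-supertransitive exactly when
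\begin{equation}\label{eq:catalan}
\tau(A^k)=C_k:=\frac1{k+1}\binom{2k}{k},\qquad 0\leq k\leq n.
\end{equation}
In that case the Jones--Wenzl projections give a simple object of $\CC$ at each depth $2j\leq n$, of dimension at least $2j+1$. Consequently
\begin{equation}\label{eq:dimbound}
\dim(\CC)\geq\max(35,\,n+1)\qquad\text{if } n\geq4 .
\end{equation}
Theorem \ref{thm:intro} is trivial for $n\leq1$, and a $1$-supertransitive subfactor is irreducible. We therefore assume $n\geq2$ from now on.

\section{Trace estimates and the integral case}\label{sec:integral}
This section shows that a finite depth subfactor of integer index is not $6$-supertransitive (Theorem \ref{thm:integral}). We compare two estimates for the spectral measure of $N_A$. When the index is an integer, this measure is Galois invariant, and its small mean forces large atoms at $0$ and $1$. The first six Catalan moments leave no room for such atoms.

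We begin with a relative version of the observation \cite[Lem.~3.1]{LR26} that weakly integral categories stay pseudounitary under Galois conjugation. The proof is a standard use of the Perron--Frobenius theorem.

\begin{lem}\label{lem:field}
Let $\CC$ be a pseudounitary fusion category generated by an object $A$, and put $K=\BQ(d(A))$. Then $\dim(\CC)$ and the dimensions of all objects of $\CC$ and of $\ZZ(\CC)$ lie in $K$. In particular, every Galois conjugate of $\CC$ over $K$ is pseudounitary.
\end{lem}
\begin{proof}
Since $A$ generates $\CC$, the nonnegative matrix $N_A$ is irreducible. Its Perron--Frobenius eigenvalue $d(A)$ is therefore simple. Hence $v=(d(W))_{W\in\Irr(\CC)}$ is the unique solution of the linear system
\[
N_A^{t}v=d(A)\,v,\qquad v_{\one}=1 .
\]
The coefficients of this system lie in $K$, and so do the entries of $v$. The other assertions follow from $d(Z)=d(F(Z))$ and the formula for $\dim(\CC)$.
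\end{proof}

Let $a\in K_0(\CC)$ be an element with $N_a$ positive semidefinite. We write $\mu_a$ for the spectral measure of $N_a$ at the basis vector $\one$. It is a probability measure on a finite set of nonnegative algebraic integers, and
\[
\int x^k\,d\mu_a(x)=\tau(a^k),\qquad k\geq 0.
\]

\begin{lem}\label{lem:invariant}
If $\CC$ is integral, then $\mu_a$ gives equal mass to Galois conjugate points.
\end{lem}
\begin{proof}
By \eqref{eq:codegree}, $\mu_a(\{x\})=\sum_E r_E(x)/f_E$, where $r_E(x)$ is the multiplicity of $x$ as an eigenvalue of $a$ on $E$. So all masses are rational. Applying $\sigma\in\Aut(\BC)$ to the integers $\tau(a^k)$ gives
\[
\sum_x\mu_a(\{x\})\,\sigma(x)^k=\sum_x\mu_a(\{x\})\,x^k,\qquad k\geq0.
\]
A finitely supported measure on $\BC$ is determined by these moments, so $\sigma_*\mu_a=\mu_a$.
\end{proof}

Siegel's theorem \cite[Thm.~III]{Siegel45} states that if $x\neq1$ is a totally positive algebraic integer, then the mean of its conjugates is at least $3/2$. This gives the trace estimate that we need.

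\begin{prop}\label{prop:siegel}
Let $\CC$ be an integral fusion category, and let $a\in K_0(\CC)$ have $N_a$ positive semidefinite. Then
\[
2\tau(a)\geq 3-3\mu_a(\{0\})-\mu_a(\{1\}).
\]
Moreover, the equalities $\tau(a^k)=C_k$ cannot hold for all $k\leq6$.
\end{prop}
\begin{proof}
Put $\alpha=\mu_a(\{0\})$ and $\beta=\mu_a(\{1\})$. By Lemma \ref{lem:invariant}, the support of $\mu_a$ is a union of Galois orbits, and $\mu_a$ is uniform on each of them. The nonzero points of the support are thus totally positive. Siegel's theorem, applied to each orbit other than $\{0\}$ and $\{1\}$, gives
\[
\tau(a)\geq\beta+\tfrac32(1-\alpha-\beta).
\]
This is the first assertion.

Suppose now that $\tau(a^k)=C_k$ for $0\le k\leq 6$, so that these moments are $1,1,2,5,14,42,132$. The first assertion gives $3\alpha+\beta\geq1$. Consider
\[
Q(x)=3x^3-18x^2+29x-9,\qquad Q(0)=-9,\quad Q(1)=5 .
\]
We have
\[
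Q(x)^2=9x^6-108x^5+498x^4-1098x^3+1165x^2-522x+81,
\]
and therefore
\[
\int Q^2\,d\mu_a=1188-4536+6972-5490+2330-522+81=23.
\]
But $\int Q^2\,d\mu_a\geq81\alpha+25\beta\geq25(3\alpha+\beta)\geq25$, a contradiction.
\end{proof}

\begin{Thm}\label{thm:integral}
A finite depth subfactor of integer index $I\geq4$ is at most $5$-supertransitive.
\end{Thm}
\begin{proof}
Its even part is integral by Lemma \ref{lem:field}. Apply Proposition \ref{prop:siegel} to $a=A$ and compare with \eqref{eq:catalan}.
\end{proof}

\begin{rmk}\label{rmk:E8}
The binary icosahedral group gives a subfactor of index $4$ with principal graph $E_8^{(1)}$ \cite{GHJ89}. This graph is a path up to depth $5$, where it branches into two edges. So the subfactor is $5$-supertransitive, and $\dim P_6=C_6+1=133$.
\end{rmk}

\begin{proof}[Proof of Corollary \ref{cor:intro}]
Put $A=X\otimes X^*$. Since $A$ is self-dual, $\dim\End(A^{\otimes3})=\tau(A^6)$. The Temperley--Lieb diagrams with loop value $d(X)\geq2$ give $C_k$ linearly independent elements of $\Hom(\one,A^{\otimes k})$. Hence $\tau(A^6)\geq132$.

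Suppose that equality holds. Then the diagrams span $\Hom(\one,A^{\otimes 6})$. Capping off the last copy of $A$ is a surjection from $\Hom(\one,A^{\otimes k})$ to $\Hom(\one,A^{\otimes (k-1)})$, and it takes diagrams to multiples of diagrams. So $\tau(A^k)=C_k$ for all $k\leq6$. In particular $X$ is simple, whence $d(A)=d(X)^2\in\BZ$. By Lemma \ref{lem:field}, the fusion subcategory generated by $A$ is integral. The matrix $N_A=N_XN_X^t$ is positive semidefinite, and so is its restriction to this subcategory. This contradicts Proposition \ref{prop:siegel}. The last assertion is Remark \ref{rmk:E8}.
\end{proof}

\section{Twist measures and the general case}\label{sec:general}
We now allow any index. Throughout this section $N\subset M$ is an $n$-supertransitive subfactor of finite depth and index $I\geq4$, with the notation of Section \ref{sec:subfactor}. Put $K=\BQ(I)$ and $h=[K:\BQ]$. The measure $\mu_A$ is now invariant only under conjugation over $K$, so Siegel's theorem no longer applies. We work with the twist instead, because its eigenvalues remain on the unit circle in every conjugate. The proof has three steps.
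\begin{itemize}
\item The equality case of a trace estimate gives a large atom at $1$ in the spectral measure of the twist (Proposition \ref{prop:atom}).
\item Supertransitivity determines the first $n$ moments of this measure, and makes every other atom small (Lemmas \ref{lem:moments} and \ref{lem:small}).
\item The vanishing of the first moment survives averaging over the Galois group, and the averaged roots of unity have bounded $\ell^3$-norm (Lemmas \ref{lem:galois} and \ref{lem:gauss}).
\end{itemize}

\begin{defn}
The \emph{twist measure} of an object $W$ of a pseudounitary fusion category $\CC$ is
\[
m_W=\frac1{\dim(\CC)}\sum_{Z\in\Irr(\ZZ(\CC))}[F(Z):W]\,d(Z)\,\delta_{\theta_Z}.
\]
We write $m_W(\zeta)$ for its mass at a root of unity $\zeta$.
\end{defn}

This measure is positive, and its $k$th moment is $\nu_k(W)$ by \eqref{eq:NS}. The triangle inequality gives the trace estimate
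\begin{equation}\label{eq:estimate}
|\nu_k(W)|\leq d(W),
\end{equation}
with equality exactly when $\theta_Z^k$ takes a single value on the simple objects $Z$ with $[F(Z):W]\neq0$.

\begin{prop}\label{prop:atom}
We have $m_Y(1)\geq1-1/\dim(\CC)$.
\end{prop}
\begin{proof}
For $Z\in\Irr(\ZZ(\CC))$ put $b(Z)=\dim\Hom_{\DD}(A,F(Z)\otimes A)$. By \eqref{eq:Morita}, the twist measure of the unit object of $\DD$ is
\[
\frac1{\dim(\CC)}\sum_Z b(Z)\,d(Z)\,\delta_{\theta_Z}.
\]
The unit object has $\nu_0=\nu_1=1$, so it attains equality in \eqref{eq:estimate} with $k=1$. Hence
\begin{equation}\label{eq:unit}
\sum_Z b(Z)\,d(Z)=\dim(\CC),\qquad\text{and}\qquad \theta_Z=1\ \text{ whenever } b(Z)\neq0 .
\end{equation}

We claim that $b(Z)\leq[F(Z):Y]$ for $Z\not\cong\one$. Let $\eta:\one\to A$ be the unit of the algebra, and let $\gamma_W:F(Z)\otimes W\to W\otimes F(Z)$ be the half-braiding of $Z$. Consider two subspaces of $\Hom_{\CC}(\one,F(Z)\otimes A)$:
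\[
U=\{f\otimes\eta: f\in\Hom_{\CC}(\one,F(Z))\},\qquad
V=\{\psi\circ\eta:\psi\in\Hom_{\DD}(A,F(Z)\otimes A)\}.
\]
Then $\dim U=[F(Z):\one]$. A module map out of $A$ is determined by its composite with $\eta$, so $\dim V=b(Z)$.

Suppose that $f\otimes\eta=\psi\circ\eta$. Since $\psi$ is a right module map, $\psi=f\otimes\id_A$. Since it is a left module map, $\psi=\gamma_A^{-1}\circ(\id_A\otimes f)$. So the identity
\[
\gamma_W\circ(f\otimes\id_W)=\id_W\otimes f
\]
holds for $W=A$. The objects $W$ for which it holds are closed under tensor products, direct sums and direct summands. As $A$ generates $\CC$, it holds for all $W$. This says that $f$ is a morphism $\one\to Z$ in $\ZZ(\CC)$, so $f=0$. Thus $U\cap V=0$. Since $A$ is self-dual, we obtain
\[
[F(Z):\one]+b(Z)\leq[F(Z):A]=[F(Z):\one]+[F(Z):Y],
\]
which proves the claim.

Finally $b(\one)=1$, so the claim and \eqref{eq:unit} give
\[
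m_Y(1)\geq\frac1{\dim(\CC)}\sum_{Z\not\cong\one}b(Z)\,d(Z)=1-\frac1{\dim(\CC)} .\qedhere
\]
\end{proof}

Supertransitivity enters through the next computation.

\begin{lem}\label{lem:moments}
We have $\nu_0(Y)=I-1$, $\nu_1(Y)=0$, and $\nu_k(Y)=1$ for $2\leq k\leq n$.
\end{lem}
\begin{proof}
The first two values follow from $d(A)=I$ and $[Y:\one]=0$. For $2\leq k\leq n$, the space $\Hom_{\CC}(\one,A^{\otimes k})$ has a basis indexed by the noncrossing partitions of $\BZ/k\BZ$, and the rotation permutes this basis by translation. A translation invariant partition is the partition into the cosets of a subgroup. It is noncrossing only when the subgroup is trivial or is the whole group. Hence $\nu_k(A)=2$, and $\nu_k(Y)=\nu_k(A)-\nu_k(\one)=1$.
\end{proof}

\begin{lem}\label{lem:small}
For every root of unity $\zeta\neq1$,
\[
m_Y(\zeta)\leq\frac1{\dim(\CC)}+\frac{I}{n+1}.
\]
\end{lem}
\begin{proof}
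By Lemma \ref{lem:moments}, the measures $m_Y$ and
\[
\delta_1+(I-2-2\cos s)\,\frac{ds}{2\pi}
\]
on the circle $z=\exp(is)$ have the same moments of orders $0,1,\dots,n$. Both are real, so the same holds for orders $-1,\dots,-n$. We may therefore test them against the normalized Fej\'er kernel
\[
\Phi(z)=\Bigl|\frac1{n+1}\sum_{j=0}^n(z/\zeta)^j\Bigr|^2 .
\]
It satisfies $0\leq \Phi\leq1$ and $\Phi(\zeta)=1$, and its mean over the circle is $1/(n+1)$. Since $m_Y$ is positive and $I-2-2\cos s\leq I$,
\[
m_Y(\zeta)+m_Y(1)\Phi(1)\leq\int \Phi\,dm_Y\leq \Phi(1)+\frac I{n+1}.
\]
By Proposition \ref{prop:atom}, $(1-m_Y(1))\Phi(1)\leq1/\dim(\CC)$, and the lemma follows.
\end{proof}

We turn to Galois conjugation. Let $e$ be the Frobenius--Schur exponent of $\CC$, let $\Omega$ be the group of $e$th roots of unity, and put $G=(\BZ/e\BZ)^\times$. We identify $G$ with the Galois group of $\BQ(\Omega)$, so that $t\in G$ acts by $\sigma_t(\zeta)=\zeta^t$. By \eqref{eq:NS}, $I=\nu_e(A)$. This is the trace of an operator whose $e$th power is the identity, so $K\subseteq\BQ(\Omega)$. The subgroup $H\leq G$ fixing $K$ therefore has index $h$.

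\begin{lem}\label{lem:galois}
For every $t\in H$ we have $\sum_{\zeta\in\Omega}m_Y(\zeta)\,\zeta^t=0$.
\end{lem}
\begin{proof}
For $t=1$ the sum is $\nu_1(Y)=0$. All masses $m_Y(\zeta)$ lie in $K$ by Lemma \ref{lem:field}, so the general case follows by applying $\sigma_t$.
\end{proof}

For $\zeta\in\Omega$ put
\[
g(\zeta)=\frac1{|H|}\sum_{t\in H}\zeta^t .
\]
The point of the next estimate is that it does not depend on $e$.

\begin{lem}\label{lem:gauss}
We have $\sum_{\zeta\in\Omega}|g(\zeta)|^3\leq 3.1\,h^3$.
\end{lem}
\begin{proof}
Write $g=\sum_\chi g_\chi$, where $\chi$ runs over the $h$ characters of $G$ that are trivial on $H$, and
\[
g_\chi(\zeta)=\frac1{|G|}\sum_{t\in G}\chi(t)\zeta^t .
\]
By the triangle inequality in $\ell^3(\Omega)$, it suffices to prove $\sum_\zeta|g_\chi(\zeta)|^3\leq3.1$ for each $\chi$.

Let $c$ be the conductor of $\chi$, let $\zeta$ have order $k$, and let $\varphi$ be Euler's function. If $c\nmid k$, then $\chi$ is nontrivial on the kernel of $G\to(\BZ/k\BZ)^\times$, and $g_\chi(\zeta)=0$. If $c\mid k$, then $\varphi(k)g_\chi(\zeta)$ is a Gauss sum of the induced character modulo $k$ at a primitive $k$th root of unity. Such a sum has absolute value $\sqrt c$ when $k/c$ is squarefree and coprime to $c$, and vanishes otherwise \cite[Thms.~9.7 and 9.10]{MV07}. There are $\varphi(k)$ roots of unity of order $k$, so
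\[
\sum_\zeta|g_\chi(\zeta)|^3\leq\sum_{\substack{r\text{ squarefree}\\ (r,c)=1}}\frac{c^{3/2}}{\varphi(cr)^2}
=\prod_{p^a\,\|\,c}\frac{p^{2-a/2}}{(p-1)^2}\ \prod_{p\,\nmid\, c}\frac{p^2-2p+2}{(p-1)^2}.
\]
A conductor is never congruent to $2$ modulo $4$, so $a\geq2$ when $p=2$. It follows that $p^{2-a/2}\leq p^2-2p+2$ in all cases except $p^a=3$, where the ratio of the two sides is $3\sqrt3/5<1.04$. Hence
\[
\sum_\zeta|g_\chi(\zeta)|^3\leq1.04\prod_p\Bigl(1+\frac1{(p-1)^2}\Bigr).
\]
The factors at $p=2,3,5,7$ have product $2\cdot\frac54\cdot\frac{17}{16}\cdot\frac{37}{36}<2.74$. The remaining factors have product at most $\exp\bigl(\sum_{j\geq5}(2j)^{-2}\bigr)\leq \exp(1/16)<1.07$. Finally, $1.04\cdot2.74\cdot1.07<3.1$.
\end{proof}

\begin{Thm}\label{thm:main}
An $n$-supertransitive subfactor of finite depth and index $I\geq4$ satisfies
\[
n<4\,[\BQ(I):\BQ]^3\,I^3 .
\]
\end{Thm}
\begin{proof}
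We may assume $n\geq4$, so that \eqref{eq:dimbound} applies. The total mass of $m_Y$ is $I-1$. Together with Proposition \ref{prop:atom} and Lemma \ref{lem:small}, this gives
\[
m_Y(1)\geq\frac{34}{35},\qquad \max_{\zeta\neq1}m_Y(\zeta)\leq\frac{I+1}{n+1},\qquad\sum_{\zeta\neq1}m_Y(\zeta)\leq I-1 .
\]
Averaging Lemma \ref{lem:galois} over $t\in H$, and using $g(1)=1$, we obtain
\[
m_Y(1)=-\sum_{\zeta\neq1}m_Y(\zeta)\,g(\zeta).
\]
H\"older's inequality with exponents $3/2$ and $3$, followed by Lemma \ref{lem:gauss}, now yields
\begin{align*}
\Bigl(\frac{34}{35}\Bigr)^3
&\leq\Bigl(\sum_{\zeta\neq1}m_Y(\zeta)^{3/2}\Bigr)^2\sum_{\zeta}|g(\zeta)|^3\\
&\leq\Bigl(\max_{\zeta\neq1}m_Y(\zeta)\Bigr)\Bigl(\sum_{\zeta\neq1}m_Y(\zeta)\Bigr)^2\cdot3.1\,h^3
\leq\frac{3.1\,h^3(I+1)(I-1)^2}{n+1}.
\end{align*}
Since $(I+1)(I-1)^2<I^3$ and $3.1\cdot(35/34)^3<4$, we conclude that $n+1<4h^3I^3$.
\end{proof}

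\begin{Cor}\label{cor:sequence}
Consider a sequence of finite depth subfactors whose indices lie in a bounded subset of $[4,\infty)$ and whose supertransitivities tend to infinity. Then the degrees of the indices over $\BQ$ tend to infinity. In particular, each index value occurs only finitely often in the sequence.
\end{Cor}
\begin{proof}
By Theorem \ref{thm:main}, $h>(n/4)^{1/3}/I$.
\end{proof}

\section{Supertransitivity and the primes dividing the global index}\label{sec:primes}
The averaging in Section \ref{sec:general} is unnecessary when $H$ contains a small integer greater than $1$, since Lemmas \ref{lem:moments} and \ref{lem:galois} then conflict directly. In this section we use this to obtain a bound that is independent of the size of the index, and we compare it with the known examples.

We need the Cauchy theorem for spherical fusion categories \cite[Thm.~3.9]{BNRW16}. It states that $\dim(\CC)$ and the Frobenius--Schur exponent $e$ have the same prime ideal factors in $\BZ[\Omega]$. In particular, a rational prime divides $e$ if and only if it divides the norm of $\dim(\CC)$.

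\begin{Thm}\label{thm:prime}
Let $N\subset M$ be an $n$-supertransitive subfactor of finite depth and index $I\geq4$, and put $h=[\BQ(I):\BQ]$. If the prime $p$ does not divide the norm of the global index, then $n<p^h$.
\end{Thm}
\begin{proof}
By the Cauchy theorem $p\nmid e$, so $p$ defines an element of $G$. The group $G/H$ has order $h$, so the class of $t=p^h$ lies in $H$. Lemma \ref{lem:galois} and \eqref{eq:NS} give $\nu_t(Y)=0$. As $t\geq2$, Lemma \ref{lem:moments} forces $t>n$.
\end{proof}

Theorems \ref{thm:main}, \ref{thm:integral} and \ref{thm:prime} together prove Theorem \ref{thm:intro}.

\begin{rmk}
The Haagerup subfactor has index $(5+\sqrt{13})/2$, and its even part has $e=39$ \cite{AH99,Izumi01}. The extended Haagerup subfactor has cubic index, and its even part has $e=65$ \cite{BMPS12,GM17}. Taking $p=2$ gives $n\leq3$ in the first case and $n\leq7$ in the second. Both bounds are attained.
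\end{rmk}

\begin{rmk}\label{rmk:limit}
Our arguments use $I\geq4$ only for the linear independence of the Temperley--Lieb diagrams and for \eqref{eq:dimbound}. The subfactor with principal graph $A_{\ell-1}$ has index $4\cos^2(\pi/\ell)<4$. For large $\ell$ it satisfies \eqref{eq:catalan}, \eqref{eq:dimbound} and Lemma \ref{lem:moments} with $n=\ell-2$, while its index has degree $\varphi(\ell)/2$. So the dependence on $h$ in Theorem \ref{thm:main} can only be removed by an argument that distinguishes $I\geq4$ from $I<4$. We do not know such an argument. Nor do we know whether the dependence on the size of $I$ can be removed when $h\geq2$, as Theorem \ref{thm:integral} does for $h=1$.
\end{rmk}

\end{document}
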